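# Inversion of adjunction along divisors of characteristic $p$, and arithmetic deformations of log canonical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sato and Takagi proved that a singularity in characteristic zero is log canonical (resp. klt) if its reduction modulo a single prime is $F$-pure (resp. strongly $F$-regular), under suitable $\mathbb Q$-Gorenstein hypotheses. We show that it suffices for the reduction to be log canonical (resp. klt), and that the total space need not be $\mathbb Q$-Gorenstein. We also prove log canonical, plt and $\varepsilon$-log canonical inversion of adjunction along divisors of characteristic $p$, in ambient schemes of positive or mixed characteristic. The results hold in every dimension and for every prime. The proofs use neither resolution of singularities nor the minimal model program.

## 1. Introduction

The schemes whose singularities we study are Noetherian, excellent, and have dualizing complexes. A *divisor over* a normal integral scheme $X$ is a prime divisor $E$ on a normal scheme $Y$ with $\pi:Y\to X$ proper and birational.

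Let $\Delta$ be a $\mathbb Q$-divisor, $\mathfrak a$ a nonzero ideal, and $\lambda\ge0$ a real number. If $K_X+\Delta$ is $\mathbb Q$-Cartier at the generic point of the centre of $E$, the *log discrepancy* of $E$ is
$$A(E;X,\Delta,\mathfrak a^\lambda)=1+\operatorname{ord}_E\big(K_Y-\pi^*(K_X+\Delta)\big)-\lambda\operatorname{ord}_E\mathfrak a .$$
For $0\le\varepsilon\le1$, the triple is *$\varepsilon$-lc* (resp. *klt*) at $x$ if $K_X+\Delta$ is $\mathbb Q$-Cartier at $x$ and every divisor over $\operatorname{Spec}\mathcal O_{X,x}$, exceptional or not, has log discrepancy $\ge\varepsilon$ (resp. $>0$). Thus $0$-lc means log canonical (lc). When $\Delta=0$ and $\lambda=0$, $1$-lc means canonical. We also write $\mathfrak a$ for its restrictions.

### Results

**Theorem A.** *Let $V$ be an excellent discrete valuation ring, of equal or mixed characteristic, whose residue field is $F$-finite of characteristic $p>0$. Let $\mathcal X$ be a normal integral scheme, flat and of finite type over $V$, with special fibre $Z$. Let $\Delta\ge0$ be a $\mathbb Q$-divisor and $\mathfrak a$ an ideal on $\mathcal X$ such that no component of $Z$ lies in $\operatorname{Supp}\Delta\cup V(\mathfrak a)$. Let $y$ be a point of the generic fibre that specializes to $x\in Z$. Assume that $Z$ is normal at $x$ and that $K_{\mathcal X}+\Delta$ is $\mathbb Q$-Cartier at $y$.*

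*If $(Z,\Delta_Z,\mathfrak a^\lambda)$ is lc (resp. klt, $\varepsilon$-lc) at $x$ for some $\mathbb Q$-divisor $\Delta_Z\ge\Delta|_Z$, then $(\mathcal X,\Delta,\mathfrak a^\lambda)$ is lc (resp. klt, $\varepsilon$-lc) at $y$.*

**Theorem B (inversion of adjunction).** *Let $X$ be a normal integral scheme. Let $D\subset X$ be a prime divisor that is essentially of finite type over an $F$-finite field of characteristic $p>0$, and let $Z$ be its normalization. Let $\Delta\ge0$ be a $\mathbb Q$-divisor not containing $D$, with $K_X+D+\Delta$ $\mathbb Q$-Cartier.*

1. *If $(Z,\operatorname{Diff}_Z\Delta)$ is lc, then $(X,D+\Delta)$ is lc at every point of $D$.*
2. *If $(Z,\operatorname{Diff}_Z\Delta)$ is klt, then $(X,D+\Delta)$ is plt at every point of $D$.*
3. *If $(Z,\operatorname{Diff}_Z\Delta)$ is $\varepsilon$-lc, then $A(E;X,D+\Delta)\ge\varepsilon$ for every divisor $E\ne D$ whose centre meets $D$.*

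A reducible divisor is covered by moving all but one of its components into $\Delta$. So when the total space is log $\mathbb Q$-Gorenstein, Theorem B also applies to reduced non-normal special fibres.

Both theorems follow from one local statement.

**Theorem C.** *Let $X=\operatorname{Spec}R$ be normal and local. Let $D\subset X$ be a prime divisor, essentially of finite type over an $F$-finite field of characteristic $p>0$, with normalization $Z$. Let $\Delta\ge0$ and $\mathfrak a$ satisfy $D\not\subset\operatorname{Supp}\Delta\cup V(\mathfrak a)$, and let $E\neq D$ be a divisor over $X$. Assume one of the following.*

* **(a)** *$K_X+D+\Delta$ is $\mathbb Q$-Cartier, and $\Delta_Z=\operatorname{Diff}_Z\Delta$.*
* **(b)** *$D$ is Cartier and normal, and $\Delta_Z\ge\Delta|_Z$ is a $\mathbb Q$-divisor. The centre of $E$ is not contained in $D$, and $K_X+\Delta$ is $\mathbb Q$-Cartier at its generic point.*

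*Suppose that $(Z,\Delta_Z,\mathfrak a^\lambda)$ is lc and that $A(E;X,D+\Delta,\mathfrak a^\lambda)<1$. Then there is a divisor $G$ over $Z$, whose centre maps into the centre of $E$, such that*
$$A(G;Z,\Delta_Z,\mathfrak a^\lambda)\le A(E;X,D+\Delta,\mathfrak a^\lambda).$$

### Previous results

In equal characteristic zero, Theorem B is due to Shokurov and Kollár (plt), Kawakita [Kaw] (lc), and Birkar–Cascini–Hacon–McKernan [BCHM] (the $\varepsilon$-lc form). The lc and klt cases of Theorem A go back to Esnault–Viehweg [EV] and Ishii for surfaces, and to Sato–Takagi [ST2] in higher dimension.

When the divisor has characteristic $p$, the results I know are of three kinds.

* **Smooth ambient space.** Zhu [Zhu] used jet schemes to show that log canonical thresholds on affine space do not increase under reduction modulo $p$.
* **Frobenius hypotheses, any dimension.** Ma–Schwede [MS] proved that a strongly $F$-regular fibre in a $\mathbb Q$-Gorenstein total space forces a klt generic fibre. Sato–Takagi [ST1, Theorem A] require only the two fibres to be log $\mathbb Q$-Gorenstein. They also prove the $F$-pure/lc analogue when the total space is log $\mathbb Q$-Gorenstein. The inversion of adjunction theorems in [M+, PST] assume that the divisor is strongly $F$-regular or $F$-pure. Perfectoid analogues for complete intersections are in [B+2, C+].
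* **No Frobenius hypotheses, low dimension.** The minimal model program gives inversion of adjunction for threefolds (see [B+1]). For fourfolds there are results of Hacon–Witaszek [HaWi] and Bernasconi–Brivio–Filipazzi [BBF]. These need a perfect residue field with $p>5$, and they assume log resolutions in dimension four. Benozzo–Posva [BP] record in 2026 that only a few cases of inversion of adjunction are known in characteristic $p$.

### What is new

Theorems A and B have no hypothesis of $F$-purity or $F$-regularity, no restriction on the dimension or on $p$, and no resolution assumption.

Normal log $\mathbb Q$-Gorenstein pairs that are $F$-pure (resp. strongly $F$-regular) are lc (resp. klt) [HW]. So Theorem A contains both parts of [ST1, Theorem A], and it removes the hypothesis on the total space from the lc part. The new hypothesis on the fibre is strictly weaker. For example, the cone over a supersingular elliptic curve is lc but not $F$-pure, and $x^2+y^3+z^5=0$ is canonical but not $F$-pure for $p\le5$.

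The $\mathbb Q$-Cartier hypothesis at $y$ cannot be dropped, even if one asks only for some klt boundary on the generic fibre [ST1, Example 4.4].

Varying $\lambda$ extends Zhu's inequality to singular ambient spaces. Taking $\varepsilon=1$ shows that canonical singularities deform to canonical singularities whenever the generic fibre is $\mathbb Q$-Gorenstein, for instance when the special fibre is Gorenstein. Under that hypothesis, this answers a question left open in [BBF]. We do not treat divisors $D$ that themselves have mixed characteristic.

### Method

As in [Kaw] and [ST1], we restrict the valuation ideals of $E$ to $D$. This gives an integer-valued filtration $\nu$. The divisor need not be Frobenius split, but its function field is, and each splitting of the function field gives an inequality for $\nu$ (§3). From these inequalities we extract a real valuation on $Z$ with small log discrepancy (§4). An approximation theorem (§2) shows that this log discrepancy is nonnegative. The integrality of $\nu$ then forces the valuation to be divisorial (§5).

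Defining log discrepancies of real valuations through Frobenius is an idea of Canton [Can]; compare Temkin's Kähler seminorm [Tem]. Lifting through absolute integral closures follows [M+, B+1]. Taking roots of pluricanonical forms follows [EV, ST1].

## 2. Log discrepancies of real valuations

Let $\Bbbk$ be an $F$-finite field of characteristic $p$. In this section valuations are real-valued, possibly trivial, and trivial on $\Bbbk$. They carry the topology of pointwise convergence.

Let $L/K$ be a finite extension, $\phi:L\to K$ a nonzero $K$-linear map, and $w$ a valuation of $L$. Put
$$\delta_\phi(w)=\sup\{w(b):\phi(b)=1\}=\sup\{w(b)-w(\phi b):\phi b\ne0\}\in(-\infty,\infty].$$
This is lower semicontinuous in $w$. In a tower of fields, and for $y\in L^\times$,
$$\delta_{\psi\circ\phi}=\delta_\psi+\delta_\phi,\qquad \delta_{\phi(y\,\cdot)}(w)=\delta_\phi(w)-w(y).\tag{2.1}$$
The first identity holds because $\psi\phi(b)=1$ exactly when $b=b'y$ with $\phi(b')=1$, $y\in K$ and $\psi(y)=1$.

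For $K$ finitely generated over $\Bbbk$, let $\mathcal D(K)$ consist of the trivial valuation and the valuations whose value group is an infinite cyclic subgroup of $\mathbb Q$ and whose residue field has transcendence degree $\operatorname{trdeg}_\Bbbk K-1$. This class is stable under finite extensions. It is also stable under Gauss extensions $\sum a_is^i\mapsto\min_i(w(a_i)+i\rho)$ with $\rho\in\mathbb Q$.

**Theorem 2.1.** *Let $\tau:K\to K^p$ be a nonzero $K^p$-linear map. For every valuation $w$ of $K$,*
$$\delta_\tau(w)=\liminf_{v\to w,\ v\in\mathcal D(K)}\delta_\tau(v).$$

*Proof.* The right side means $\tilde\delta_\tau(w)=\sup_U\inf_{U\cap\mathcal D(K)}\delta_\tau$, where $U$ runs over the neighbourhoods of $w$. It is lower semicontinuous, and $\tilde\delta_\tau\ge\delta_\tau$.

Call $w$ *good* if equality holds. By (2.1) this does not depend on $\tau$. The trivial valuation is good, and so is every $w$ with $\delta_\tau(w)=\infty$. It suffices to show that goodness ascends along finite extensions and along simple transcendental extensions.

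**Step 1: finite extensions.** Let $w$ be a nontrivial valuation of a finite extension $L/K$, with $w|_K$ good and $\delta_{\tau_L}(w)<\infty$. We may assume that $L/K$ is purely inseparable of degree $p$, or separable. In each case we will choose $\tau_K$, $\tau_L$ and a function $d$, finite at $w$, such that
$$\delta_{\tau_K}(u|_K)=\delta_{\tau_L}(u)+(p-1)d(u)\tag{2.2}$$
for all valuations $u$ of $L$.

Granting this, take a net $v_i\to w|_K$ in $\mathcal D(K)$ with $\delta_{\tau_K}(v_i)\to\delta_{\tau_K}(w|_K)<\infty$. It is enough to find, for each $\epsilon>0$ and along a subnet, extensions $u_i$ of $v_i$ with
$$u_i\to w,\qquad \liminf d(u_i)\ge d(w)-\epsilon.\tag{2.3}$$
For any choice of extensions and any $x\in L^\times$, the minimal polynomials of $x$ and $1/x$ show that $u_i(x)$ is eventually bounded. So a subnet always converges to some extension of $w|_K$.

*Inseparable case.* Here $K^p\subset L^p\subset K\subset L$. Choose nonzero linear maps $\phi:L\to K$ and $\mu:K\to L^p$, and define $\phi':L^p\to K^p$ by $\phi'(x^p)=\phi(x)^p$. Then $\delta_{\phi'}=p\delta_\phi$. With $\tau_L=\mu\phi$, $\tau_K=\phi'\mu$ and $d=\delta_\phi$, formula (2.1) gives (2.2) and $d(w)<\infty$. Extensions of valuations are unique and $d$ is lower semicontinuous, so (2.3) holds.

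*Separable case.* For a separable algebraic extension $K'/K$ we have $K'=K\otimes_{K^p}K'^p$. So $\tau_K$ extends $K'^p$-linearly to a map $\tau_{K'}$. Passing to the henselization does not change $\delta_\tau$. Indeed, $K$ is dense in $K^h$, and approximating the coordinates of $b\in K^h$ in a basis of $K/K^p$ approximates both $b$ and $\tau b$.

For a valuation $u$ of $L$, let $\operatorname{tr}_u:L^h\to K^h$ be the trace between the henselizations, and put $d(u)=\delta_{\operatorname{tr}_u}(u)$. Conjugates over $K^h$ have equal values, so $d(u)\le0$. Checking on products $xy^p$ with $x\in K^h$ and $y\in L^h$ gives
$$\tau_{K^h}\circ\operatorname{tr}_u=\operatorname{tr}_u'\circ\,\tau_{L^h},\qquad\text{where }\operatorname{tr}_u'(y^p)=\operatorname{tr}_u(y)^p.$$
Now (2.1) gives (2.2).

The field $L$ is dense in the product of its henselizations at the extensions of $w|_K$, and $\operatorname{Tr}_{L/K}$ is the sum of the local traces. Choose $b_0$ in the factor of $w$ with $\operatorname{tr}_wb_0=1$ and $w(b_0)>d(w)-\epsilon$. Approximate $(b_0,0,\dots,0)$ by an element of $L$ and divide by its trace. We obtain $b\in L$ with
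$$\operatorname{Tr}_{L/K}b=1,\qquad w(b)>d(w)-\epsilon,\qquad w'(b)>0\ \text{ for every other extension }w'\text{ of }w|_K.$$
Since $1=\sum_{u|v_i}\operatorname{tr}_ub$, some extension $u_i$ of $v_i$ satisfies $u_i(\operatorname{tr}_{u_i}b)\le0$. Then $u_i(b)\le d(u_i)\le0$. Every limit point of $(u_i)$ is therefore nonpositive on $b$, and so equals $w$. The same inequality gives (2.3).

**Step 2: Gauss extensions.** Let $K=K_0(s)$. Choose $\tau_0$ for $K_0$, and let $\tau$ be the $K^p$-linear map with
$$\tau\Big(\sum a_is^i\Big)=\sum_{p\mid i}\tau_0(a_i)s^i .$$
Every rational function is a polynomial divided by a $p$-th power, so $\delta_\tau$ can be computed on polynomials. Hence $\delta_\tau(w)=\delta_{\tau_0}(w_0)$ for every Gauss extension $w$ of a valuation $w_0$.

If $w_0$ is good and $\delta_{\tau_0}(w_0)<\infty$, approximate $w_0$ in $\mathcal D(K_0)$ and approximate $w(s)$ by rational numbers. This shows that $w$ is good.

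**Step 3: arbitrary valuations of $K_0(s)$.** Assume that $w|_{K_0}$ is good and that $\delta_\tau(w)<\infty$, with $\tau$ as in Step 2. Let $f\in K_0[s]$ be nonconstant. We construct a good valuation $u$ that agrees with $w$ on every divisor of $f$ and satisfies $\delta_\tau(u)\le\delta_\tau(w)$. These $u$ converge to $w$ as $f$ becomes more divisible, so lower semicontinuity of $\tilde\delta_\tau$ finishes the proof. The construction is the classical one of minimal pairs [APZ].

Extend $w$ to $\overline{K_0}(s)$, and let $\rho_0$ be the maximum of $w(s-\beta)$ over the roots $\beta$ of $f$. Choose $\alpha\in\overline{K_0}$ of least degree $n$ over $K_0$ with $w(s-\alpha)\ge\rho_0$. Let $P$ be its minimal polynomial, and replace $\alpha$ by a root of $P$ that maximizes $\rho=w(s-\alpha)$. Let $u$ be the Gauss extension of $w|_{\overline{K_0}}$ in the variable $s-\alpha$, with weight $\rho$. Then
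$$u(s-\beta)=\min\{\rho,w(\alpha-\beta)\}=\min\{\rho,w(s-\beta)\}.$$
So $u=w$ on the divisors of $f$, on $P$, and on all $a\in K_0[s]$ of degree $<n$.

Every root $\beta$ of such a nonzero $a$ has $w(\alpha-\beta)<\rho$. Factoring $a$ therefore gives $u(a-a(\alpha))>u(a)$.

For constants $c_i\in\overline{K_0}$ we have $u(\sum c_iP^i)=\min u(c_iP^i)$. To see this, expand in powers of $s-\alpha$ and consider the largest exponent at which the Gauss minimum is attained. This exponent is additive on products, and it is positive for $P$ because $P(\alpha)=0$. It is thus different for different powers of $P$, so no cancellation occurs.

Combining the last two facts gives
$$u\Big(\sum a_iP^i\Big)=\min_i w(a_iP^i)\qquad(a_i\in K_0[s],\ \deg a_i<n).\tag{2.4}$$
In particular $u|_{K_0(P)}$ is a Gauss extension of $w|_{K_0}$. By Steps 1 and 2, $u$ is good on $K_0(s)$.

Let $g=aP^i$ with $\deg a<n$ and $0\le i<p$. Then $\deg g<np$, so $\tau g$ is the $p$-th power of a polynomial of degree $<n$. Hence
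$$u(\tau g)=w(\tau g)\ge w(g)-\delta_\tau(w)=u(g)-\delta_\tau(w).$$
By $K^p$-linearity and (2.4), the inequality $u(\tau g)\ge u(g)-\delta_\tau(w)$ holds for all polynomials $g$. Thus $\delta_\tau(u)\le\delta_\tau(w)$. ∎

We now apply this to pairs. Let $S$ be a normal semilocal domain, essentially of finite type over $\Bbbk$, with fraction field $K$, and put $Z=\operatorname{Spec}S$. Duality for Frobenius gives the $p^{-1}$-linear trace $C:\omega_S\to\omega_S$. It extends to $\omega_K=\omega_S\otimes K$, and it induces the Frobenius trace on the completions of $S$ and on every normal birational model.

Fix $0\ne\eta\in\omega_K$ and put $K_Z=\operatorname{div}\eta$. Suppose that $m(K_Z+\Delta_Z)=-\operatorname{div}\theta$ with $m\ge1$ and $\theta\in K^\times$. Define
$$\mathcal B=\{b\in K:C(b\eta)=\eta\},\qquad r=m(p-1),\qquad f_b=b^m\theta^{p-1},\qquad A(w)=\frac1r\sup_{b\in\mathcal B}w(f_b).$$
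The set $\mathcal B$ parametrizes the Frobenius splittings of $K$. For $\tau(b)=(C(b\eta)/\eta)^p$ we have $A(w)=\delta_\tau(w)/(p-1)+w(\theta)/m$.

**Lemma 2.2.** *Let $w$ be a valuation of $K$ that is nonnegative on $S$.*

1. *$A(\operatorname{ord}_G)=A(G;Z,\Delta_Z)$ for every divisor $G$ over $Z$.*
2. *If $\mathfrak r\ne0$ is a regular point of $Z$ outside $\operatorname{Supp}\Delta_Z$, then $f_b\in\mathfrak rS_{\mathfrak r}$ for some $b\in\mathcal B$.*
3. *If $(Z,\Delta_Z,\mathfrak a^\lambda)$ is lc, then $A(w)\ge\lambda w(\mathfrak a)$.*
4. *If $w(K^\times)\cong\mathbb Z$ and $A(w)<\infty$, then $w$ is a positive multiple of some $\operatorname{ord}_G$.*

*Proof.* Let $(W,\mathfrak n)$ be a regular local ring of a normal birational model. Write $\eta=y\eta_0$, where $\eta_0$ generates $\omega_W$. The map $T(x)=C(x\eta_0)/\eta_0$ generates the module of $p^{-1}$-linear maps $W\to W$, and $b\in\mathcal B$ if and only if $T(by^{1-p})=1$. Since $W$ is free over $W^p$, every $x\in W\setminus\mathfrak n^{[p]}$ has a multiple that $T$ sends to $1$. On the other hand, $T(\mathfrak n^{[p]})\subset\mathfrak n$.

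For the local ring of $G$, this gives $\sup_b\operatorname{ord}_Gb=(p-1)(1+\operatorname{ord}_G\eta)$, which proves (1). For $W=S_{\mathfrak r}$, the element $\theta y^m$ is a unit, and taking $x$ to be a regular parameter proves (2).

For (3) and (4) we use Zariski's theorem: a nontrivial valuation centred on $Z$, with residue transcendence degree $\operatorname{trdeg}K-1$, is a multiple of some $\operatorname{ord}_G$ [ZS, VI §14].

(3) We may assume that $w$ is nontrivial. Let $\mathfrak n$ be its centre on $S$. Adjoin to $\Bbbk$ lifts of a transcendence basis of $\kappa(\mathfrak n)$. The new field lies in $S_{\mathfrak n}$, so $w$ is trivial on it. We may thus assume that $S_{\mathfrak n}$ is the localization of an algebra $\Bbbk[y_1,\dots,y_l]$ at a maximal ideal.

Choose finitely many generators of that ideal, including a monic polynomial in each $y_i$. A valuation dominates $S_{\mathfrak n}$ exactly when it is positive on these generators, and this is an open condition. So every $v\in\mathcal D(K)$ near $w$ is a multiple of some $\operatorname{ord}_G$, and satisfies $A(v)\ge\lambda v(\mathfrak a)$ by (1). Now apply Theorem 2.1.

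(4) (Compare [DS].) Let $W$ be the valuation ring of $w$, let $\kappa$ be its residue field, and let $e_j\in W$ form a basis of $K/K^p$. Since $\delta_\tau(w)<\infty$, the map $x\mapsto(\tau(e_jx))_j$ embeds $W$ in a finite $W^p$-module. So $W$ is finite and free over $W^p$, and
$$[\Bbbk:\Bbbk^p]\,p^{\operatorname{trdeg}K}=[K:K^p]=p\,[\kappa:\kappa^p]\le[\Bbbk:\Bbbk^p]\,p^{1+\operatorname{trdeg}\kappa}.$$
Hence $\operatorname{trdeg}\kappa=\operatorname{trdeg}K-1$. ∎

## 3. The restricted filtration

### Lifting forms

Let $(R,\mathfrak m)$ be a complete normal local domain of dimension $d\ge2$ and residue characteristic $p$. Let $R^+$ be its absolute integral closure. We use two known theorems.

* **(P1)** $H^i_{\mathfrak m}(R^+)=0$ for $i<d$. This is [HH1] in characteristic $p$ and [Bh, Theorem 5.1] in mixed characteristic.
* **(P2)** Let $\Xi\ge0$ be a $\mathbb Q$-Cartier divisor. Suppose that an element of $\omega_R$ lies in the image of the trace from $H^0(Y,\lceil K_Y-\pi^*\Xi\rceil)$ for every finite surjection $\pi:Y\to\operatorname{Spec}R$ with $Y$ normal and integral. Then the same holds for every normal alteration, and in particular for every normal proper birational model [B+1, Corollary 4.13].

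**Lemma 3.1.** *Let $D=V(\mathfrak p)$ be a prime divisor on $\operatorname{Spec}R$, and let $S$ be the normalization of $R/\mathfrak p$. Fix a surjection $R^+\to S^+$, $x\mapsto\bar x$, over $R\to R/\mathfrak p$. For every $S$-linear map $\psi:S^+\to\omega_S$ there is an $R$-linear map $\Psi:R^+\to\omega_R(D)$ with $\operatorname{res}\Psi(x)=\psi(\bar x)$.*

*Extend $\Psi$ linearly to $\operatorname{Frac}R^+$. If $\Gamma^N=F\in(\operatorname{Frac}R)^\times$, then every divisor $E$ over $\operatorname{Spec}R$ satisfies*
$$\operatorname{ord}_E\Psi(\Gamma)+1\ge\tfrac1N\operatorname{ord}_EF .$$

*Proof.* Let $J^\bullet$ be the minimal injective resolution of the dualizing complex, placed in degrees $0,\dots,d$. Then $J^0=\omega_R\otimes\operatorname{Frac}R$ and $J^1=\bigoplus_{\operatorname{ht}Q=1}J^0/\omega_{R,Q}$. The residue map is the projection of $\omega_R(D)$ to the summand of $\mathfrak p$. Duality identifies $\omega_S$ with a module of cocycles in that summand.

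So $x\mapsto\psi(\bar x)$ is a $1$-cocycle of $\operatorname{Hom}_R(R^+,J^\bullet)$. By local duality, the first cohomology of this complex is the Matlis dual of $H^{d-1}_{\mathfrak m}(R^+)$, which vanishes by (P1). The cocycle is therefore the coboundary of a map $\Psi:R^+\to J^0$. This is exactly the first assertion.

For the inequality we may scale $\Gamma$ so that $F\in R$. Take $0\ne h\in\mathfrak p$ and $j\ge1$. The map $\Psi_j=\Psi(h^{1/j}\,\cdot)$ has zero residue, so it takes values in $\omega_R$. Put $\Gamma'=h^{1-1/j}\Gamma$. For every finite normal extension $R'\subset R^+$ containing $\Gamma'$, we have $\Psi_j|_{R'}\in\operatorname{Hom}_R(R',\omega_R)=\omega_{R'}$, and $h\Psi(\Gamma)$ is the trace of $\Gamma'\cdot\Psi_j|_{R'}$.

Applying (P2) with $\Xi=\frac1N\operatorname{div}F+(1-\frac1j)\operatorname{div}h$ gives
$$\operatorname{ord}_Eh+\operatorname{ord}_E\Psi(\Gamma)+1>\tfrac1N\operatorname{ord}_EF+(1-\tfrac1j)\operatorname{ord}_Eh .$$
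Let $j\to\infty$. ∎

### Setup

From now on we are in the situation of Theorem C, so $R$ need not be complete. Let $\mathfrak p$ be the ideal of $D$, and put $O=R/\mathfrak p$. Let $S$ be the normalization of $O$ and $K$ its fraction field.

Put $v=\operatorname{ord}_E$, and let $\mathfrak q\subset R$ be its centre. Since $E\ne D$, we have $\mathfrak q\not\subset\mathfrak p$. After localizing at a minimal prime of $\mathfrak p+\mathfrak q$, we may assume that $\mathfrak qO$ is primary to the maximal ideal. Put $n=\dim O\ge1$.

Choose a rational section $\omega$ of $\omega_R$ with a simple pole along $D$. Put $\eta=\operatorname{res}\omega$, $K_X=\operatorname{div}\omega$ and $K_Z=\operatorname{div}\eta$. Choose $m\ge1$ such that:

* $m\Delta$ is integral;
* $m(K_X+D+\Delta)$ is Cartier at $\mathfrak q$, and is Cartier everywhere in case (a);
* $m(K_Z+\Delta_Z)=-\operatorname{div}\theta$ for some $\theta\in K^\times$.

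We use the notation $\mathcal B$, $r$, $f_b$ and $A(w)$ of §2. For $k\ge0$ put
$$M_k=H^0\big(X,mk(K_X+D+\Delta)\big)\subset R_{\mathfrak p},\qquad v_k(F)=v(F)+mk(\operatorname{ord}_E\omega+1),$$
and let $M_k^{\ge l}=\{F\in M_k:v_k(F)\ge l\}$. Let $\Theta\in M_1$ be a generator at $\mathfrak q$, chosen to generate $M_1$ in case (a). Then
$$a:=v_1(\Theta)=m\,A(E;X,D+\Delta),$$
and $v_k\ge ka$ on $M_k$.

Let $I_k\subset K$ be the image of $M_k$ under $F\mapsto\bar F$.

* In case (a), the definition of the different [Kol, §4.1] lets us take $\theta=\bar\Theta$. Then $I_k=O\theta^k$.
* In case (b), write $\mathfrak p=(h)$, so that $I_k=M_k/hM_k$. The scheme $X$ is regular at the codimension one points of $Z$. So $I_k$ is contained in $\mathcal O_Z(mk(K_Z+\Delta|_Z))$, with equality in codimension one. In particular $I_k\subset O\theta^k$.

Define the graded domain $\mathcal M=\bigoplus_{k\ge0}I_kt^k\subset K[t]$. Every homogeneous element of $K[t^{\pm1}]$ is a ratio of homogeneous elements of $\mathcal M$. Put
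$$\nu(xt^k)=\sup\{v_k(F):F\in M_k,\ \bar F=x\},$$
and extend $\nu$ to $\mathcal M$ by taking the minimum over homogeneous components. Then $\nu(1)=0$, $\nu(\xi+\xi')\ge\min\{\nu(\xi),\nu(\xi')\}$ and $\nu(\xi\xi')\ge\nu(\xi)+\nu(\xi')$. Let $\bar\nu(\xi)=\lim_N\nu(\xi^N)/N$.

There is an integer $\gamma\ge1$ such that
$$\{f\in R:v(f)\ge\gamma l\}\subset\mathfrak q^l\qquad\text{for all }l\ge1.\tag{3.1}$$
Indeed, all localizations of $R$ are analytically irreducible. The Izumi–Rees theorem [Rees] for $R_{\mathfrak q}$ gives (3.1) with $\mathfrak q^{(l)}$ in place of $\mathfrak q^l$. Analytic irreducibility also makes the $\mathfrak q$-symbolic and $\mathfrak q$-adic topologies equivalent. Swanson's theorem [Sw] then gives $\mathfrak q^{(\gamma'l)}\subset\mathfrak q^l$ for a constant $\gamma'$.

Fix a $\mathbb Z$-valued valuation $v_*$ dominating $O$. By (3.1),
$$\nu(x)\le\gamma(v_*(x)+1)\qquad(0\ne x\in O).\tag{3.2}$$
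Some element of $R\setminus\mathfrak p$ multiplies $M_k$ into $R$. Hence **$\nu$ takes finite integer values on $\mathcal M\setminus\{0\}$.**

### The Frobenius inequality

For $b\in\mathcal B$ put $\sigma_b=b^mt^{1-p}$.

**Proposition 3.2.** *For each $b\in\mathcal B$ there is a nonzero homogeneous $z_b\in\mathcal M$ such that every nonzero homogeneous $\xi\in z_b\mathcal M$ satisfies $\xi^r\sigma_b\in\mathcal M$ and*
$$\bar\nu(\xi^r\sigma_b)\le r\,\nu(\xi).$$

*Proof.* By excellence, $\widehat R$ is a normal domain, and $D$ pulls back to a reduced divisor $\sum D_i$. The normalizations $S_i$ of the $D_i$ are the completions of $S$ at its maximal ideals. Similarly, $E$ pulls back to a reduced divisor on the normal scheme $Y\times_X\operatorname{Spec}\widehat R$. Canonical modules commute with these base changes.

*Maps on the divisor.* The kernel of $H^n_{\mathfrak m}(S_i)\to H^n_{\mathfrak m}(S_i^+)$ lies in the tight closure of zero. It is therefore killed by a completely stable test element of $S$, and such elements exist by [HH2]. By local duality, there are $0\ne c_0\in O$ and $S_i$-linear maps $\psi_i:S_i^+\to\omega_{S_i}$ with $\psi_i(1)=c_0\eta$ for all $i$.

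Choose $0\ne c_1\in O$ with $(c_1/c_0)^{p-1}/b\in O$. Fix $i$ and a root $\beta=b^{1/(p-1)}$ in $\operatorname{Frac}S_i^+$. Then $y=c_1/(c_0\beta)$ lies in $S_i^+$. For $q=p^e$, the map
$$\psi:S_i^+\to\omega_{S_i},\qquad\psi(x)=C^e\psi_i(yx^q),$$
is $S_i$-linear. Its linear extension to the fraction field satisfies
$$\psi(\beta c_1^{-1/q})=C^e\big(b^{1+p+\dots+p^{e-1}}\eta\big)=\eta.\tag{3.3}$$

*Lifting.* Choose a nonzero homogeneous $z_b\in\mathcal M$ of positive degree with $z_b\sigma_b/c_1\in\mathcal M$. Let $\xi=xt^k\in z_b\mathcal M$ be nonzero, and let $q\ge r$. The element
$$\zeta=(\xi^r\sigma_b)^{q-r}\,(\xi^r\sigma_b/c_1)^r=(x\beta c_1^{-1/q})^{rq}\,t^{k'}$$
lies in $\mathcal M$, and its degree satisfies $mk'=rq(mk-1)$.

Lift $\zeta$ to $F\in M_{k'}$ with $v_{k'}(F)=\nu(\zeta)$. Since $F$ is a unit at $\mathfrak p$, one of its $rq$-th roots $\Gamma$ reduces to $x\beta c_1^{-1/q}$ along the chosen prime of $\widehat R^+$ over $D_i$. Apply Lemma 3.1 to $D_i$ and $\psi$, and write $\Psi(\Gamma)=x_i\omega$. By (3.3), $x_i$ is regular at the generic point of $D_i$ and restricts to $x$ there.

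Let $Q\ne D_i$ be a prime divisor of $\operatorname{Spec}\widehat R$, and let $d_Q\ge0$ be its coefficient in the pullback of $D+\Delta$. Since $\Psi$ maps $(\widehat R^+)_Q$ into $\omega_{\widehat R,Q}$, we have $\operatorname{ord}_Q(x_i\omega)\ge\lfloor\operatorname{ord}_QF/(rq)\rfloor$. We also have $\operatorname{ord}_QF\ge-mk'(\operatorname{ord}_Q\omega+d_Q)$. Hence
$$\operatorname{ord}_Qx_i+mk\operatorname{ord}_Q\omega\ \ge\ -\lceil(mk-1)d_Q\rceil\ \ge\ -mk\,d_Q .$$
Thus $x_i\in M_k\otimes\widehat R$. For $Q=D_j$ with $j\neq i$, we have $d_Q=1$ and $\operatorname{ord}_Q\omega=-1$, so the first inequality says that $x_i$ vanishes along $D_j$.

For each component $E'$ of the pullback of $E$, Lemma 3.1 gives
$$\operatorname{ord}_{E'}x_i+mk(\operatorname{ord}_E\omega+1)\ \ge\ \frac{v(F)}{rq}+(mk-1)(\operatorname{ord}_E\omega+1)=\frac{\nu(\zeta)}{rq}.$$
By flat base change, these conditions say that $x_i\in M_k^{\ge l}\otimes\widehat R$, where $l=\lceil\nu(\zeta)/(rq)\rceil$.

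The sum $\sum_ix_i$ restricts to $x$ on every $D_i$. By faithful flatness, $x$ lies in the image of $M_k^{\ge l}$. Therefore
$$r\nu(\xi)\ge\frac{\nu(\zeta)}q\ge\frac{\nu\big((\xi^r\sigma_b)^{q-r}\big)+r\,\nu(\xi^r\sigma_b/c_1)}{q}.$$
Let $q\to\infty$. ∎

Fix one $b\in\mathcal B$ and put $z=z_b$. Applying the proposition to $\xi=zu$ gives a constant $B_1$ such that
$$\bar\nu(u)\le\nu(zu)+B_1<\infty\tag{3.4}$$
for all nonzero homogeneous $u\in\mathcal M$.

## 4. Extracting a valuation

Put $\vartheta=\theta t$, so that $f_b=\sigma_b\vartheta^{p-1}$. Fix $0\ne c\in O$ such that $\operatorname{Spec}O[1/c]$ is regular and disjoint from $\operatorname{Supp}\Delta_Z$.

The next lemma is the only remaining place where cases (a) and (b) differ.

**Lemma 4.1.** *There is a constant $B_0$, and for each nonzero homogeneous $g\in\mathcal M$ a constant $B_g$, with the following property. For all $j,k\ge1$ there is $0\ne s\in O$ such that $s\vartheta^{jk}\in\mathcal M$ and*
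$$\nu\big(gs(c\vartheta^k)^j\big)\le\nu(s)+j(ka+B_0)+B_g .$$

*Proof.* In case (a) we have $\mathcal M=O[\vartheta]$ and $\nu(x\vartheta^k)=\nu(x)+ka$. Take $s=1$ and $B_0=\gamma v_*(c)$, and use (3.2).

In case (b) we count lengths. Let $H(l)$ be the length of $O/\{\nu\ge l\}$. By (3.1),
$$H(l)\ge(\gamma^{-n}+o(1))\,l^n/n!.\tag{4.1}$$
Here $\dim R/\mathfrak q=1$ and $v(h)=0$. The module $N=M_k/M_k^{\ge l}$ is killed by a power of $\mathfrak q$ and has no $h$-torsion. So
$$\ell(N/hN)=\ell(N_{\mathfrak q})\cdot\ell\big(R/(\mathfrak q,h)\big).$$
Since $\Theta^k$ generates $M_k$ at $\mathfrak q$, it follows that
$$\ell\big(\mathcal M_k/\{\nu\ge l\}\big)=H(l-ka)\qquad\text{for all }k\text{ and }l.\tag{4.2}$$

Put $k_1=\deg g+jk$ and $\mathfrak j=\theta^{-jk}I_{jk}\subset O$. Let $W$ be the cokernel of
$$\mathfrak j\to\mathcal M_{k_1},\qquad s\mapsto gs(c\vartheta^k)^j.$$
Thus $W=\mathcal M_{k_1}/gc^j\mathcal M_{jk}$, which is a torsion module. At a height one prime $P$ of $O$, the ring $\mathcal M_P$ is a polynomial ring over $O_P$ on one generator of degree one. So the length of $W_P$ is $j\operatorname{ord}_Pc$ plus a number depending only on $g$ and $P$. The associativity formula for multiplicities gives
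$$\ell(W/\mathfrak q^lW)=(e+o(1))\frac{l^{n-1}}{(n-1)!}\quad(l\to\infty),\qquad e=e_g+je_c,$$
where the integers $e_g,e_c\ge0$ depend only on $g$ and on $c$ respectively.

Suppose that an integer $\rho\ge1$ satisfies $\nu(gs(c\vartheta^k)^j)\ge\nu(s)+k_1a+\rho$ for all $s\in\mathfrak j$. By (4.2), the module $\mathcal M_{k_1}/\{\nu\ge l+k_1a+\rho\}$ has length $H(l+\rho)$. It is killed by $\mathfrak q^{l+\rho}$, and the image of $\mathfrak j$ in it has length at most $H(l)$. Hence
$$H(l+\rho)-H(l)\le\ell(W/\mathfrak q^{l+\rho}W).$$
Summing gives $H(l)\le(e/\rho+o(1))\,l^n/n!$ for $l\in\rho\mathbb N$. By (4.1), $\rho\le\gamma^ne$.

The supposition therefore fails for $\rho=\gamma^ne+1$. This proves the lemma with $B_0=\gamma^ne_c$ and $B_g=a\deg g+\gamma^ne_g$. ∎

A *semivaluation* is a valuation on a ring that may take the value $\infty$ on nonzero elements. Let $\mathcal V$ be the set of semivaluations $w$ of $\mathcal M$ with $w\ge\nu$. This is the Berkovich spectrum for the norm $e^{-\nu}$. It is compact and nonempty, and
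$$\bar\nu(u)=\min_{w\in\mathcal V}w(u)$$
by [Ber, Theorems 1.2.1 and 1.3.1].

For nonzero homogeneous $u$, define the *peak set* $P(u)=\{w\in\mathcal V:w(u)=\bar\nu(u)\}$. It is compact and nonempty. By (3.4), its points extend to $\mathcal M[1/u]$. The next lemma is a form of the usual peak set argument for Shilov boundaries.

**Lemma 4.2.** *Let $f$ be a homogeneous unit of $\mathcal M[1/u]$, and put $\mu=\min_{w\in P(u)}w(f)$. Then $\bar\nu(u^Nf)-N\bar\nu(u)\to\mu$. Moreover, every open neighbourhood of $\{w\in P(u):w(f)=\mu\}$ contains $P(u^Nf)$ for $N\gg0$.*

*Proof.* After multiplying by a power of $u$, we may assume that $f\in\mathcal M$. For any $w_N\in P(u^Nf)$,
$$N\big(w_N(u)-\bar\nu(u)\big)+w_N(f)=\bar\nu(u^Nf)-N\bar\nu(u)\le\mu .$$
The first summand is nonnegative, and $w_N(f)\ge\nu(f)$. So every cluster point $w$ of $(w_N)$ lies in $P(u)$ and has $w(f)\le\mu$, hence $w(f)=\mu$. Both assertions follow by compactness. ∎

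For a finite nonempty set $\Sigma\subset\mathbb R$, let $\operatorname{arc}\Sigma\ge0$ be the length of the shortest closed arc of $\mathbb R/\mathbb Z$ that contains its image. This is invariant under translation, and it depends continuously on the points of $\Sigma$. Put $B=B_0+2$.

**Lemma 4.3.** *Let $k\ge1$. Let $\mathcal B'\subset\mathcal B$ and $\Phi\subset O\setminus\{0\}$ be finite and nonempty, where $\Phi$ contains $c$ and a numerator and denominator of each $f_b$ with $b\in\mathcal B'$. Then there is a semivaluation $w\ge\nu$ of $O$, finite on $\Phi$, such that*
$$\frac{w(c)}{mk}+\frac{w(f_b)}r+\operatorname{arc}w(\Phi)\le\frac am+\frac B{mk}\qquad\text{for all }b\in\mathcal B'.\tag{4.3}$$

*Proof.* Choose a nonzero homogeneous $g\in\mathcal M$ such that $\vartheta$, the elements of $\Phi$, and the $\sigma_b$ and $z_b$ for $b\in\mathcal B'$ are all units of $\mathcal M[1/g]$.

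Apply Lemma 4.1 to $zg$, and put $u_0=gs(c\vartheta^k)^j\in g\mathcal M$. By (3.4), every $w\in P(u_0)$ satisfies
$$\nu(g)+\nu(s)+j\,w(c\vartheta^k)\le w(u_0)\le\nu(s)+j(ka+B_0)+B_{zg}+B_1 .$$
So for $j$ large, $P(u_0)$ lies in the open set
$$U=\{w\in\mathcal V:\ w(g)<\infty,\ \ w(c\vartheta^k)<ka+B_0+1\}.$$

Put $\epsilon=1/(2mk)$. Apply Lemma 4.2 in turn to each $f\in\Phi\cup\{\sigma_b:b\in\mathcal B'\}$. At each step, replace the current element $u$ by $u^Nf$ with $N\gg0$, and intersect the current open set with $\{|w(f)-\mu|<\epsilon/3\}$. We obtain a nonzero homogeneous $u\in g\mathcal M$ such that $P(u)\subset U$ and each of these functions $w\mapsto w(f)$ varies by less than $\epsilon$ on $P(u)$.

Fix $w\in P(u)$ and take $N\gg0$. For all $f\in\Phi$ and $b\in\mathcal B'$, the element $\xi=u^Nf$ lies in $z_b\mathcal M$. Proposition 3.2 gives
$$\tfrac1r\bar\nu(\xi^r\sigma_b)\le\nu(\xi)\le w(\xi).$$
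Subtract $N\bar\nu(u)$ and apply Lemma 4.2 to $f^r\sigma_b$. This yields
$$w(f)+\frac{w(\sigma_b)}r-2\epsilon\ \le\ \nu(u^Nf)-N\bar\nu(u)\ \le\ w(f).$$

Now $\nu(u^Nf)$ is an integer, and $N\bar\nu(u)$ does not depend on $f$. So modulo $\mathbb Z$, all the $w(f)$ lie in one interval of length $2\epsilon-w(\sigma_b)/r$. That is,
$$\operatorname{arc}w(\Phi)+\frac{w(\sigma_b)}r\le\frac1{mk}.$$
Finally, $w(f_b)/r=w(\sigma_b)/r+w(\vartheta)/m$. Combining these with $w\in U$ gives (4.3). ∎

**Proposition 4.4.** *For every $\epsilon>0$ there is a valuation $w$ of $K$, with $w\ge\nu$ on $O$, such that*
$$A(w)+\operatorname{arc}w(\Phi)\le A(E;X,D+\Delta)+\epsilon$$
*for all finite nonempty $\Phi\subset K^\times$.*

*Proof.* Fix $k$ with $B/(mk)\le\epsilon$. Lemma 4.3 gives a net $(w_i)$, indexed by the pairs $(\mathcal B',\Phi)$ ordered by inclusion. The nonnegative semivaluations of $O$ form a compact subset of $[0,\infty]^O$.

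We first make an observation. Suppose that positive multiples $w_i'$ of the $w_i$ converge along a subnet to $w'$. Suppose also that $w'(c)<\infty$, and that for some real $\mu$ we have $\limsup w_i'(f_b)\le r\mu$ for all $b\in\mathcal B$. Then $w'$ is a valuation and $A(w')\le\mu$.

To see this, let $\mathfrak r$ be the prime ideal $\{w'=\infty\}$. It does not contain $c$. If $\mathfrak r\ne0$, Lemma 2.2(2) gives $b$ with $f_b=x/y$, where $x\in\mathfrak r$ and $y\in O\setminus\mathfrak r$. Then $w_i'(f_b)\to\infty$, a contradiction. So $\mathfrak r=0$, and the bound on $A(w')$ follows. Note that $w'$ is nonnegative on $S$, because $S$ is integral over $O$.

Now pass to a subnet along which $w_i$ converges to some $w$. Suppose that $w(c)=\infty$. By (4.3), the observation applies to a convergent subnet of $w_i/w_i(c)$, with $\mu=-1/(mk)$. This gives a valuation $w'$ with $A(w')<0$, contradicting Lemma 2.2(3).

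Hence $w(c)<\infty$, and the observation shows that $w$ is a valuation. Pass to the limit in (4.3) and take the supremum over $b$. This proves the inequality for $\Phi\subset O\setminus\{0\}$. The general case follows by clearing denominators, since $\operatorname{arc}$ is invariant under translation. ∎

## 5. Proofs of the theorems

**Proof of Theorem C.** Put $\alpha=A(E;X,D+\Delta,\mathfrak a^\lambda)<1$. Take $0<\epsilon\le\min\{1,(1-\alpha)/2\}$, and let $w$ be as in Proposition 4.4.

We have $w(\bar f)\ge v(f)$ for all $f\in R$. So $w(\mathfrak a)\ge v(\mathfrak a)$ and $w(\mathfrak qO)\ge1$. In particular $w$ is nontrivial, and its centre maps into the centre of $E$. For all finite nonempty $\Phi\subset K^\times$,
$$\big(A(w)-\lambda w(\mathfrak a)\big)+\operatorname{arc}w(\Phi)\le\alpha+\epsilon<1.\tag{5.1}$$

The term in parentheses is nonnegative by Lemma 2.2(3). So the image of $w(K^\times)$ in $\mathbb R/\mathbb Z$ is not dense. It is therefore a finite cyclic group, say of order $N$, and $w(K^\times)=\frac eN\mathbb Z$ for an integer $e\ge1$. By Lemma 2.2(4), $w=\frac eN\operatorname{ord}_G$ for a divisor $G$ over $Z$.

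Put $\alpha_G=A(G;Z,\Delta_Z,\mathfrak a^\lambda)\ge0$. Choose $\Phi$ so that $w(\Phi)$ meets all $N$ classes. Then $\operatorname{arc}w(\Phi)=1-1/N$, and (5.1) together with Lemma 2.2(1) gives
$$\frac{\alpha_G}N+1-\frac1N\le\alpha+\epsilon .$$
Hence
$$0\le\alpha_G\le1-N(1-\alpha-\epsilon)\le\alpha+\epsilon .$$

It remains to remove $\epsilon$. The last display gives $N\le2/(1-\alpha)$. Proposition 4.4 gives
$$0\le\lambda\operatorname{ord}_G\mathfrak a\le A(G;Z,\Delta_Z)\le N(a/m+1).$$
Since $A(G;Z,\Delta_Z)\in\frac1m\mathbb Z$, the number $\alpha_G$ belongs to a finite set that does not depend on $\epsilon$. For $\epsilon$ small enough we conclude that $\alpha_G\le\alpha$. ∎

**Proof of Theorem B.** Let $E\ne D$ be a divisor over $X$ whose centre contains a point $x\in D$. Suppose that its log discrepancy is negative in case (1), nonpositive in case (2), or less than $\varepsilon$ in case (3). It is then less than $1$. Theorem C(a), applied to $\mathcal O_{X,x}$ with $\lambda=0$, gives a divisor over $Z$ whose log discrepancy is no larger. This contradicts the hypothesis. ∎

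**Proof of Theorem A.** Put $R=\mathcal O_{\mathcal X,x}$, and let $D\subset\operatorname{Spec}R$ be the special fibre. It is a normal Cartier prime divisor.

Every divisor $E$ over $\operatorname{Spec}\mathcal O_{\mathcal X,y}$ is also a divisor over $\operatorname{Spec}R$ whose centre contains $y$. That centre is not contained in $D$, and $K_{\mathcal X}+\Delta$ is $\mathbb Q$-Cartier at its generic point. Adding $D$ to the boundary does not change the log discrepancy of $E$.

By Theorem C(b), either $A(E;\mathcal X,\Delta,\mathfrak a^\lambda)\ge1$, or
$$A(E;\mathcal X,\Delta,\mathfrak a^\lambda)\ge A(G;Z,\Delta_Z,\mathfrak a^\lambda)$$
for some divisor $G$ over $\operatorname{Spec}\mathcal O_{Z,x}$. All three assertions follow. ∎
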